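\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{Def}[thm]{Definition}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{que}[thm]{Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\e}{\varepsilon}

\begin{document}
\title{A characterization of nearly commuting matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
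By theorems of Lin and of Loring and S\o rensen, two almost commuting Hermitian (respectively, real symmetric) matrices are close to two commuting ones, uniformly in the size of the matrices. We prove that the real statement remains true for three and for four matrices. It is false for five. More generally, for tuples of any length, real or complex, we determine exactly which almost commuting tuples of self-adjoint matrices are close to commuting tuples. For three Hermitian matrices, the only obstruction is the asymmetry of the spectra of the matrices $\sum_i (H_i-x_i)\otimes\sigma_i$, where $x\in\R^3$ and the $\sigma_i$ are the Pauli matrices. The proof applies the trace kernel method, as used by Nawata for the Razak-Jacelon algebra, successively at finitely many orders of magnitude of the rank.
\end{abstract}
\maketitle

\section{Introduction}

A tuple of self-adjoint matrices is almost commuting if its commutators are small in operator norm, and nearly commuting if it is close to a commuting tuple. The problem of comparing these notions, independently of the size of the matrices, goes back to Rosenthal and Halmos \cite{Ha}. Lin \cite{Lin} proved that they agree for pairs of Hermitian matrices (see also \cite{FR}). They do not agree for triples \cite{V}, \cite{Dav}. Loring and S\o rensen \cite{LS} proved Lin's theorem for pairs of real symmetric matrices, and Boersema, Loring and Ruiz \cite{BLR} found obstructions for longer real tuples. The statement fails for five real symmetric matrices. To the best of our knowledge, the cases of three and four matrices have remained open. We settle both.

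\begin{thmA} (Corollary \ref{cor:real}) \ \\
Let $d\leq 4$. For every $\e>0$ there is $\delta>0$ with the following property. If $k\in\N$ and $H_1,\dots,H_d\in M_k(\R)$ are symmetric contractions with $\|[H_i,H_j]\|<\delta$ for all $i,j$, then there are commuting symmetric matrices $H_1',\dots,H_d'\in M_k(\R)$ with $\|H_i-H_i'\|<\e$ for all $i$.
\end{thmA}

When obstructions exist, one wants a complete list of them. For a triple $H$ of Hermitian $k\times k$ matrices and $x\in\R^3$, consider the spectral localizer (see \cite{Lo})
$$
L_x(H):=\sum_{i=1}^3 (H_i-x_i)\otimes\sigma_i,
$$
where $\sigma_1,\sigma_2,\sigma_3$ are the Pauli matrices. With eigenvalues listed in decreasing order, put
$$
\operatorname{asym}(H):=\sup_{x\in\R^3}\ \max_{1\leq l\leq 2k}\big|\lambda_l(L_x(H))-\lambda_l(-L_x(H))\big|.
$$
This number vanishes for commuting triples. By Weyl's inequality it is therefore at most $2\sum_i\|H_i-H_i'\|$ for every commuting Hermitian triple $H'$. We prove the converse.

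\begin{thmB} (Theorem \ref{thm:triple}) \ \\
For every $\e>0$ there is $\delta>0$ with the following property. If $H$ is a triple of Hermitian contractions of any size with $\|[H_i,H_j]\|<\delta$ and $\operatorname{asym}(H)<\delta$, then there are commuting Hermitian matrices $H_i'$ with $\|H_i-H_i'\|<\e$.
\end{thmB}

As in \cite{Lin} and \cite{FR}, such statements are lifting problems. Let $\F$ be $\R$ or $\C$, and let $\M$ be a norm ultraproduct of the algebras $M_{k_n}(\F)$. Asymptotically commuting $d$-tuples define a homomorphism from $C([-1,1]^d,\F)$ to $\M$, and we ask whether it lifts to a sequence of homomorphisms. For a Hermitian matrix-valued function $h$, let $h^{\downarrow}$ be the diagonal matrix-valued function that lists the eigenvalues of $h$ in decreasing order. The following theorem answers the question in every dimension.

\begin{thmC} (Theorem \ref{thm:general}) \ \\
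Let $X$ be a compact polyhedron. A unital homomorphism $\varphi\colon C(X,\F)\to\M$ lifts if and only if it satisfies the following conditions: \ \\
(i) $\varphi(h)$ and $\varphi(h^{\downarrow})$ are unitarily equivalent for every $k$ and every Hermitian $h\in M_k(C(X,\C))$, \ \\
(ii) the reduced $KK$-class of $\varphi$ vanishes on every subpolyhedron of $X$ that contains the spectrum of $\varphi$. \ \\
If $X$ is a polyhedron in $\R^4$, then (ii) can be omitted.
\end{thmC}

Earlier work restricts either the space or the map. For spaces of dimension at most two, the lifting problem is governed by $K$-theory \cite{ELP}, \cite{GL}. Enders and Shulman \cite{ES} showed that, for finite-dimensional $X$, all homomorphisms from $C(X,\C)$ lift exactly when $\dim X\leq 2$ and $H^2(X;\mathbb{Q})=0$. Theorem \ref{thm:real} is the real counterpart of their result for polyhedra. In higher dimensions the $K$-theory class is not a sufficient invariant \cite{GL}. The positive results known to us there either allow extra eigenvalues to be added \cite{Dad}, or assume that the map is full, so that every open set carries a fixed proportion of the dimension. The recent uniqueness theorem of Hua and White \cite{HW} is of the second kind. We make no assumption of either kind.

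Our method comes from Nawata's characterization of the Razak-Jacelon algebra \cite{Na}, which builds on an idea of Schafhauser \cite{Sc}. There a homomorphism is first constructed modulo the trace kernel ideal. The remaining obstruction lies in a $KK$-group, which vanishes, and an absorption theorem converts this vanishing into an actual homomorphism. Absorption requires fullness, which is automatic in \cite{Na} because the domain is simple. In Theorem A, the vanishing of the $KK$-group is supplied by
$$
KO_{-1}(\R)=KO_{-2}(\R)=KO_{-3}(\R)=0.
$$

The difficulty is the absence of fullness. Different parts of the joint spectrum may have multiplicities of entirely different orders of magnitude, and infinitely many orders may occur. Each order has its own trace kernel ideal. We show that one small perturbation leaves only finitely many relevant orders, and makes the map full on a subcomplex at each of them. The trace kernel argument can then be repeated finitely often with no further error.

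Section \ref{sec:pre} computes the $KK$-groups that we need. In Section \ref{sec:summand}, we split off liftable summands. Section \ref{sec:uniqueness} contains a stable uniqueness theorem over both fields and the passage from one order of magnitude to the next. In Section \ref{sec:existence}, we construct lifts. Theorems A, B and C are proved in Section \ref{sec:main}.

\section{Preliminaries}\label{sec:pre}

Throughout, $\F$ is $\R$ or $\C$, and C$^*$-algebras are over $\F$. We write $C(X)$ for $C(X,\F)$. Homomorphisms are $*$-preserving and need not be unital. They are extended to matrix algebras and to complexifications without change of notation. The letter $X$ denotes a compact polyhedron with a fixed metric.

\subsection{Ultraproducts and ranks}

Fix a free ultrafilter $\omega$ on $\N$ and positive integers $k_n$, and put
$$
\M:=\prod_n M_{k_n}(\F)\Big/\{(x_n)_n \mid \lim_{n\to\omega}\|x_n\|=0\}.
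$$
By a \textit{number} we mean a real sequence modulo equality on a set in $\omega$. Numbers form an ordered field. For numbers $s\geq 0$ and $r>0$, we write $s=O(r)$ if $s\leq lr$ for some $l\in\N$, and $s\ll r$ if $ls\leq r$ for all $l\in\N$. We call $r$ \textit{infinite} if $1\ll r$.

Every projection $e\in\M$ lifts to a sequence of projections. Their ranks define a number $\rk e$, which determines $e$ up to Murray-von Neumann equivalence. If $e=\sum_i e_ix_i$ with finitely many projections $e_i$, then $\rk e\leq\sum_i\rk e_i$. Suprema and infima of finitely many projections are always formed on chosen lifts.

\subsection{Trace kernel ideals}

For a number $r\geq 1$, let $J_r$ be the closed ideal of $\M$ generated by the projections of rank $\ll r$. For $r=(k_n)_n$ this is the usual trace kernel ideal, while $J_1=0$. A projection lies in $J_r$ if and only if its rank is $\ll r$. If $\|x+J_r\|<\e$, then $\|(1-q)x\|<\e$ for some projection $q\in J_r$.

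\begin{lem}\label{lem:K0}
Let $p\in\M\setminus J_r$ be a projection, and let $B:=p\M p/pJ_rp$. \ \\
(i) Unitaries, and self-adjoint elements with finite spectrum, lift from $M_k(B)$ to elements of the same kind in $M_k(p\M p)$. \ \\
(ii) The rank identifies $K_0(B)$ with
$$
\{m\text{ an integer-valued number}\mid |m|=O(\rk p)\}\big/\{m\mid |m|\ll r\}.
$$
This group is torsion-free, and it is divisible if $r$ is infinite. It is a pure subgroup of $K_0(\M/J_r)$.
\end{lem}
\begin{proof}
(i) Take any lift, given by a sequence of matrices. In the first case, use polar decompositions with unitary factors. In the second case, apply a step function that takes values in the spectrum and is constant near each spectral value.

(ii) If $e$ and $e'$ are projections with $e-e'\in J_r$, then $\|(e-e')(1-q)\|<1$ for a projection $q\in J_r$. Hence $|\rk e-\rk e'|\leq\rk q\ll r$. The same holds in matrix algebras. Together with (i), this gives the identification. The group is a convex subgroup of the totally ordered group $K_0(\M/J_r)$, so it is torsion-free and pure. If $r$ is infinite, remainders upon division by $l\in\N$ are $\ll r$.
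\end{proof}

\subsection{$KK$-theory}

We use Kasparov's $KK$-theory over $\F$, which is developed for both fields in \cite{Kas}. For a unital C$^*$-algebra $B$, the functor $Y\mapsto KK_*(C(Y),B)$ is a homology theory on compact polyhedra with coefficients $K_*(B)$. For $B=\F$ it is real or complex $K$-homology, denoted by $K_*^{\F}(Y)$. We write $K^0(Y)$ for complex $K$-theory.

\begin{pro}\label{pro:KK}
Let $B$ be as in Lemma \ref{lem:K0}, and let $Y$ be a compact polyhedron. The Kasparov product
$$
K_0^{\F}(Y)\otimes K_0(B)\longrightarrow KK(C(Y),B)
$$
is an isomorphism.
\end{pro}
\begin{proof}
Put $G:=K_0(B)$. Since $G$ is flat, the product is a transformation of homology theories. So it suffices to show that $\mu\colon K_q(\F)\otimes G\to K_q(B)$ is bijective for all $q$. If $\F=\C$, then every unitary over $B$ is an exponential by Lemma \ref{lem:K0}(i). Thus $K_1(B)=0$, and Bott periodicity gives the claim.

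Let $\F=\R$. Complexification identifies $G$ with $K_0(B\otimes\C)$. We use the natural exact sequence
$$
\cdots\to KO_{q-1}(A)\xrightarrow{\eta}KO_q(A)\xrightarrow{c}K_q(A\otimes\C)\xrightarrow{\partial}KO_{q-2}(A)\xrightarrow{\eta}\cdots,
$$
in which $\eta^3=0$ (see \cite{Sch}). The product maps the sequence for $\R$, tensored with $G$, to the sequence for $B$. It is bijective on the complex terms.

If $\mu(x)=0$, then $c(x)=0$, so $x=\eta y$. Since $\eta\mu(y)=0$, we have $\mu(y)=\mu(\partial z)$ for some $z$, and $x=\eta(y-\partial z)$. Therefore $\ker\mu=\eta\ker\mu=0$. Now let $x'\in KO_q(B)$, and write $c(x')=\mu(z)$. Injectivity gives $\partial z=0$, so $z=c(x)$ for some $x$. Then $x'-\mu(x)$ lies in the image of $\eta$. Therefore $\operatorname{coker}\mu=\eta\operatorname{coker}\mu=0$.
\end{proof}

Choose a point $y_C$ in each component $C$ of $Y$. For a homomorphism $\alpha\colon C(Y)\to\M/J_r$, put
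$$
\alpha^0(f):=\sum_C f(y_C)\alpha(1_C),\qquad \kappa_Y(\alpha):=[\alpha]-[\alpha^0]\in KK(C(Y),\M/J_r).
$$
We call $\kappa_Y(\alpha)$ the \textit{reduced $KK$-class} of $\alpha$. It is additive on orthogonal sums.

\begin{cor}\label{cor:detect}
(i) If $\kappa_Y(\alpha)=0$, then $\alpha$ and $\alpha^0$ have the same $KK$-class as unital maps into the corner $\alpha(1)(\M/J_r)\alpha(1)$. \ \\
(ii) If $K_0^{\F}(Y)$ is generated by the classes of points, then $\kappa_Y(\alpha)=0$. \ \\
(iii) Assume that $r$ is infinite or that $K_0^{\F}(Y)$ is torsion-free. If $\alpha$ and $\alpha^0$ induce the same map $K^0(Y)\to K_0(\M/J_r)$, then $\kappa_Y(\alpha)=0$.
\end{cor}
\begin{proof}
We use Proposition \ref{pro:KK}. Part (i) holds because the inclusion of a pure subgroup stays injective after tensoring. In (ii), a $KK$-class is determined by its values on the projections $1_C$. For (iii), the kernel of the pairing $K_0^{\F}(Y)\to\operatorname{Hom}(K^0(Y),\Z)$ is the torsion subgroup $T$. Indeed, this is so over $\C$, and the kernel of complexification is killed by $2$. Hence $\kappa_Y(\alpha)\in T\otimes K_0(\M/J_r)=0$.
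\end{proof}

\section{Liftable summands}\label{sec:summand}

In this section we find large projections in the relative commutant of a homomorphism $\rho\colon C(X)\to\M$. Put $\rk\rho:=\rk\rho(1)$. We say that $\rho$ is \textit{supported on} a closed set $K$ if it factors through $C(K)$. The smallest such set is the spectrum $\Sp(\rho)$.

\begin{Def}
A homomorphism $\lambda\colon C(X)\to\M$ is \textit{liftable} if it is represented by homomorphisms $\lambda_n\colon C(X)\to M_{k_n}(\F)$. It is a \textit{summand} of $\rho$ if $\lambda(1)\rho(f)=\lambda(f)$ for all $f$.
\end{Def}

If $\lambda$ is a summand of $\rho$, then $\lambda(1)$ commutes with $\rho$, and $\rho-\lambda$ is a homomorphism orthogonal to $\lambda$. Orthogonal sums of liftable homomorphisms are liftable.

Over either field, each $\lambda_n$ is a direct sum of point evaluations in an orthonormal family of vectors. We refer to these points, counted with multiplicity, as the \textit{points} of $\lambda_n$. If $\lambda$ is supported on $K$, then the largest distance from a point of $\lambda_n$ to $K$ tends to zero along $\omega$. So we may and do take all points in $K$. If $K=Y$ is a polyhedron, the points can be moved to the base points $y_C$ along uniformly Lipschitz paths. Consequently
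\begin{equation}\label{eq:liftzero}
\kappa_Y(\lambda)=0\quad\text{for every liftable }\lambda\text{ supported on }Y.
\end{equation}

\begin{lem}\label{lem:diagonal}
Let $K\subseteq X$ be closed, and let $s_1\leq s_2\leq\cdots$ be numbers. Suppose that for every finite $F\subset C(X)$, $\e>0$ and $l\in\N$, there is a liftable $\lambda$ supported on $K$ with
$$
\rk\lambda\geq s_l\quad\text{and}\quad\|\lambda(1)\rho(f)-\lambda(f)\|<\e\quad(f\in F).
$$
Then $\rho$ has a liftable summand supported on $K$ whose rank is at least $s_l$ for all $l$. In particular, a point-norm limit of unital liftable homomorphisms is liftable.
\end{lem}
\begin{proof}
Take finite sets $F_l$ increasing to a dense set, and take $\lambda^l$ for $(F_l,1/l,l)$. Fix representing sequences. Choose decreasing sets $\Omega_l\in\omega$ with empty intersection, such that for $n\in\Omega_l$ the estimates for $\lambda^l$ and the inequalities $s_1\leq\dots\leq s_l$ hold in the $n$th coordinate. Put $\lambda_n:=\lambda^l_n$ for $n\in\Omega_l\setminus\Omega_{l+1}$, and $\lambda_n:=0$ for $n\notin\Omega_1$.
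\end{proof}

A projection $e\leq\rho(1)$ is \textit{localized in} a closed set $K$ (for $\rho$) if $\rho(f)e=0$ whenever $f|_K=0$. Projections localized in disjoint sets are orthogonal.

Let $g\in C(X)_+$ and $c>0$. Lift $\rho(g)$ to positive matrices in the corners given by a lift of $\rho(1)$. Their spectral projections for $[c,\infty)$ define a projection $e$, which we call a \textit{spectral projection of $\rho(g)$ at $c$}. By functional calculus,
\begin{equation}\label{eq:spectral}
e\text{ is localized in }\{g\geq c\},\qquad e\rho(f)=\rho(f)\ \text{ if $f$ vanishes on }\{g\leq c\}.
\end{equation}

\begin{lem}\label{lem:colour}
If $e$ is localized in $K$, then $\rho$ has a liftable summand supported on $K$ of rank at least $\rk e/(\dim X+1)$.
\end{lem}
\begin{proof}
Given $F$ and $\e$, cover $X$ by finitely many open sets $U_i$ on whose closures the functions in $F$ oscillate by less than $\e$. We can colour these sets with $\dim X+1$ colours so that sets of the same colour have disjoint closures. Let $(g_i)$ be a subordinate partition of unity. Choose $\tilde g_i\geq0$ supported in $U_i$ and equal to $1$ on the support of $g_i$. Let $e_i$ be a spectral projection of $\rho(\tilde g_i)$ at $1/2$.

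Discard the indices with $U_i\cap K=\emptyset$. By \eqref{eq:spectral}, $e=\sum_i e_i\rho(g_i)e$. Hence for some colour the projections $e_i$ of that colour have total rank at least $\rk e/(\dim X+1)$. They are mutually orthogonal. Choose $x_i\in U_i\cap K$, and put $\lambda(f):=\sum_i f(x_i)e_i$, summing over this colour.

Each $f\in F$ is within $\e$ of a function $f'$ that equals $f(x_i)$ on each $\overline{U_i}$ of this colour. Since $\lambda(1)\rho(f')=\lambda(f)$, Lemma \ref{lem:diagonal} applies.
\end{proof}

\begin{lem}\label{lem:clean}
Let $r\geq1$ be a number and $c\in\N$. Suppose that all projections localized in $K$ have rank at most $cr$. Then $\rho$ has a liftable summand $\lambda$ such that $(\rho-\lambda)(f)\in J_r$ for every $f$ that vanishes outside $K$.
\end{lem}
\begin{proof}
Let $t$ be the supremum of $\lim_\omega\rk\lambda/r$ over the liftable summands $\lambda$ supported on $K$. Since $\lambda(1)$ is localized in $K$, we have $t\leq c$. Lemma \ref{lem:diagonal} with $s_l=(t-1/l)r$ shows that some $\lambda$ attains the supremum.

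Suppose that $f\geq0$ vanishes outside $K$ and $(\rho-\lambda)(f)\notin J_r$. Then some spectral projection of $(\rho-\lambda)(f)$ has rank not $\ll r$, and it is localized in $K$. Lemma \ref{lem:colour} gives a liftable summand of $\rho-\lambda$, supported on $K$, of rank not $\ll r$. Adding it to $\lambda$ contradicts the choice of $t$.
\end{proof}

\section{Uniqueness theorem}\label{sec:uniqueness}

For $\F=\C$, the next theorem is a well-known stable uniqueness theorem; see \cite{Dad} and \cite{DE}. We give a proof because we also need the real case. The use of quasicentral approximate units is in the spirit of \cite{GS}.

\begin{thm}\label{thm:stable}
Let $Y$ be a compact polyhedron and $B$ a unital C$^*$-algebra over $\F$. Let $\alpha,\beta\colon C(Y)\to B$ be unital homomorphisms with the same $KK$-class. For every finite $F\subset C(Y)$ and $\e>0$, there are $y_1,\dots,y_N\in Y$ and a unitary $u\in M_{N+1}(B)$ such that, for $f\in F$,
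$$
\|u\diag(\alpha(f),f(y_1),\dots,f(y_N))u^*-\diag(\beta(f),f(y_1),\dots,f(y_N))\|<\e .
$$
\end{thm}
\begin{proof}
We may assume that $F$ is a self-adjoint set of contractions, and it suffices to obtain the bound $6\e$. By \cite{Kas}, a Kasparov cycle has class zero exactly when, after addition of a degenerate cycle, it is operator homotopic to a degenerate cycle. Apply this to the cycle $(\alpha,\beta,1)$, and compress by the images of the unit. We obtain a unital representation $\pi$ of $C(Y)$ on a countably generated Hilbert $B$-module $\mathcal{E}$, and a norm continuous path $(T_t)_{t\in[0,1]}$ of adjointable operators on $B\oplus\mathcal{E}$, with the following properties. Put $\pi_+:=\alpha\oplus\pi$ and $\pi_-:=\beta\oplus\pi$. Modulo compact operators, each $T_t$ is a unitary that intertwines $\pi_+$ with $\pi_-$. The operator $T_0$ is exactly unitary and intertwines exactly, and $T_1=1$.

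Let $\eta>0$. Choose $0=t_0<\dots<t_l=1$ such that $S_i:=T_{t_i}$ satisfies $\|S_{i+1}-S_i\|<\eta$. Take $e_1,\dots,e_l$ with $e_{i+1}e_i=e_i$ from an approximate unit of compact operators that is quasicentral for $\pi_\pm$ and the $S_i$. Put
$$
e_0:=0,\quad e_{l+1}:=1,\quad d_i:=e_{i+1}-e_i,\quad S:=\sum_{i=0}^l d_iS_i.
$$
Then $S-1$ is compact. As $e_1,\dots,e_l$ move out along the approximate unit, the $d_i$ become central, and those with $i\geq1$ asymptotically annihilate each compact operator. Hence $\|S\pi_+(f)-\pi_-(f)S\|\to0$. Since $d_id_j=0$ for $|i-j|\geq2$, we also have
$$
\Big\|S^*S-1+\sum_{i<l}d_id_{i+1}(S_{i+1}-S_i)^*(S_{i+1}-S_i)\Big\|\to0.
$$
Thus $\limsup\|S^*S-1\|\leq\eta^2$, and the same holds for $SS^*$. For small $\eta$, the polar decomposition of $S$ gives a unitary $v$ such that $v-1$ is compact and $\|v\pi_+(f)-\pi_-(f)v\|<\e$ for $f\in F$.

It remains to replace $\pi$ by point evaluations. By the stabilization theorem, $\mathcal{E}$ is a direct summand of $\mathcal{H}:=\ell^2\otimes B$. Choose a partition of unity $g_1,\dots,g_L$ and points $z_i$ such that $|f-f(z_i)|\leq\e$ on the support of $g_i$ for $f\in F$. Define
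$$
V\colon\mathcal{E}\to\mathcal{H}^L,\quad V\xi:=(\pi(g_i)^{1/2}\xi)_i,\qquad\sigma(f):=\bigoplus_if(z_i)1_{\mathcal{H}}.
$$
Then $V$ is an adjointable isometry with $\|\sigma(f)V-V\pi(f)\|\leq\e$ for $f\in F$. Put $W:=1\oplus V$ and $w:=1+W(v-1)W^*$. This is a unitary, and
$$
\|w(\alpha\oplus\sigma)(f)-(\beta\oplus\sigma)(f)w\|<5\e\quad(f\in F).
$$
Since $w-1$ is compact, $w$ is a norm limit of unitaries $u\oplus1$, where $u$ acts on $B$ and finitely many coordinates of $\mathcal{H}^L$. These coordinates reduce $\sigma$, which proves the theorem.
\end{proof}

Let $\theta$ be a liftable homomorphism supported on a subpolyhedron $Y\subseteq X$. We call $\theta$ \textit{$r$-full on $Y$} if, for every open set $U$ meeting $Y$, the number of points of $\theta_n$ in $U$ is not $\ll r$. The following lemma is the trace kernel argument in the form in which we iterate it.

\begin{lem}\label{lem:step}
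Let $1\leq s\ll r$, and let $\theta$ be $r$-full on $Y$. Let $\alpha\colon C(X)\to\M$ be a homomorphism orthogonal to $\theta$ with $\rk\alpha\ll r$. Suppose that $\alpha$ induces a homomorphism $\bar\alpha\colon C(Y)\to\M/J_s$ with $\kappa_Y(\bar\alpha)=0$. Then there is an orthogonal decomposition
$$
\alpha+\theta=\alpha'+\lambda,
$$
where $\lambda$ is liftable and supported on $Y$, and $\rk\alpha'\ll s$.
\end{lem}
\begin{proof}
Put $\rho:=\alpha+\theta$, $E:=\rho(1)$ and $p:=\alpha(1)$. We may assume that $p\notin J_s$. Fix a finite set $F$ and $\e>0$. By Corollary \ref{cor:detect}(i), Theorem \ref{thm:stable} applies to $\bar\alpha$ and $\bar\alpha^0$ with $B=p\M p/pJ_sp$. It gives points $y_1,\dots,y_N$ and a unitary $u$. By Lemma \ref{lem:K0}(i), we can lift $u$ to a unitary in $M_{N+1}(p\M p)$. We can also lift $\bar\alpha^0$ to a homomorphism $\beta$ with finite spectrum in $Y$ and $\beta(1)=p$.

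We have $N\rk p\ll r$, and $\theta$ is $r$-full. So we can select $N$ disjoint families of points of $\theta_n$, each of size $\rk p$, with the $i$th family as close to $y_i$ as we wish. This gives orthogonal projections $q_1,\dots,q_N$ equivalent to $p$, and a liftable summand $\theta_0$ of $\theta$ with unit $\theta(1)-\sum q_i$, such that
$$
\Big\|\theta(f)-\theta_0(f)-\sum_if(y_i)q_i\Big\|<\e\quad(f\in F).
$$
Identify $M_{N+1}(p\M p)$ with the corner of $\M$ given by $p+\sum q_i$. Modulo $J_s$, the map $\rho$ is then within $2\e$ on $F$ of the liftable homomorphism
$$
f\mapsto u^*\Big(\beta(f)+\sum_if(y_i)q_i\Big)u+\theta_0(f).
$$
Move the points of $\theta_0$ to a sufficiently fine finite subset of $Y$. We obtain a homomorphism $\nu(f)=\sum_{i=1}^Lf(z_i)E_i$, with $z_i\in Y$ and $\sum E_i=E$, such that $\|\rho(f)-\nu(f)+J_s\|<3\e$ for $f\in F$.

Choose a projection $q\leq E$ of rank $\ll s$ with $\|(E-q)(\rho(f)-\nu(f))\|<3\e$ for $f\in F$. Using lifts, let $q'$ be the projection onto the sum of the ranges of the $E_iq$. Then $q\leq q'\leq E$, the projection $q'$ commutes with each $E_i$, and $\rk q'\leq L\rk q\ll s$. Therefore $\nu':=(E-q')\nu$ is liftable and supported on $Y$, and
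$$
\|\nu'(1)\rho(f)-\nu'(f)\|<3\e\quad(f\in F),\qquad\rk E-\rk\nu'\ll s.
$$
Lemma \ref{lem:diagonal} with $s_l=\rk E-s/l$ gives the summand $\lambda$. Put $\alpha':=\rho-\lambda$.
\end{proof}

\section{Existence theorem}\label{sec:existence}

In this section we fix a unital homomorphism $\varphi\colon C(X)\to\M$ and a triangulation of $X$ with vertex set $V$. Put $d:=\dim X$. For $v\in V$, let $\St(v)$ be the closed star of $v$, and let $g_v$ be its barycentric coordinate.

Let $e_v$ be a spectral projection of $\varphi(g_v)$ at $c:=1/(d+2)$, and put $n_v:=\rk e_v$. Choose representatives $r_1\gg r_2\gg\dots\gg r_m$ for the orders of magnitude of those $n_v$ that are infinite, and put $r_{m+1}:=1$. The case $m=0$ is allowed. Define $V_0:=\emptyset$ and
$$
V_j:=\{v\in V\mid n_v>0,\ r_j=O(n_v)\}\quad(1\leq j\leq m),\qquad Y_j:=\bigcup_{v\in V_j}\St(v).
$$
Then $\emptyset=Y_0\subseteq Y_1\subseteq\dots\subseteq Y_m$ are subcomplexes. Let $P_j$ be the supremum of the $e_v$ with $v\notin V_j$, so that $\rk P_j=O(r_{j+1})$.

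\begin{lem}\label{lem:outside}
If $f|_{Y_j}=0$, then $P_j\varphi(f)=\varphi(f)$. If a projection is localized in $\overline{X\setminus Y_j}$ for a summand of $\varphi$, then it is dominated by $P_j$.
\end{lem}
\begin{proof}
Since $\max_vg_v\geq1/(d+1)>c$, the functions $f_v:=(g_v-c)_+/\sum_w(g_w-c)_+$ form a partition of unity. By \eqref{eq:spectral}, $e_v\varphi(f_v)=\varphi(f_v)$. For $v\in V_j$, the function $f_v$ vanishes on $\overline{X\setminus Y_j}$. Thus $\varphi(f)=\sum_{v\notin V_j}e_v\varphi(f_vf)$ in the first case. In the second case, the projection $e$ satisfies $e=\sum_{v\notin V_j}e_v\varphi(f_v)e$.
\end{proof}

\begin{pro}\label{pro:decomposition}
There is an orthogonal decomposition $\varphi=\alpha+\theta$, with $\theta$ liftable, that has the following properties. \ \\
(i) For $0\leq j\leq m$, we have $\alpha(f)\in J_{r_{j+1}}$ whenever $f|_{Y_j}=0$. \ \\
(ii) $\theta$ is the orthogonal sum of a liftable homomorphism and of liftable homomorphisms $\theta_v$, $v\in V_m$, where $\theta_v$ is supported on $\St(v)$ and $n_v=O(\rk\theta_v)$.
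\end{pro}
\begin{proof}
Put $D:=2(d+1)|V|$. We construct summands $\theta_v$ of rank $\lfloor n_v/D\rfloor$, treating the vertices of $V_m$ in increasing order of $n_v$. Let $\theta'$ be the sum of those constructed before $v$. Then $\rk\theta'\leq n_v/2$. So the infimum of $e_v$ and $1-\theta'(1)$ has rank at least $n_v/2$, and it is localized in $\St(v)$ for $\varphi-\theta'$. Lemma \ref{lem:colour} gives a liftable summand of $\varphi-\theta'$, supported on $\St(v)$, of rank at least $n_v/D$. Discarding some of its points gives $\theta_v$.

Now start with $\varphi-\sum_v\theta_v$. For $j=0,\dots,m$ in turn, remove the liftable summand given by Lemma \ref{lem:clean} for $K=\overline{X\setminus Y_j}$ and $r=r_{j+1}$. The hypothesis of that lemma holds by Lemma \ref{lem:outside}, and its conclusion passes to summands. The final remainder is $\alpha$.
\end{proof}

By (i), $\alpha$ induces homomorphisms
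$$
\bar\alpha_j\colon C(Y_j)\longrightarrow\M/J_{r_{j+1}}\qquad(1\leq j\leq m).
$$
We call $\kappa_j:=\kappa_{Y_j}(\bar\alpha_j)$ the \textit{obstruction classes} of the decomposition.

\begin{thm}\label{thm:existence}
If $\kappa_1,\dots,\kappa_m$ all vanish, then there is a unital liftable homomorphism $\varphi'$ such that, for all $f\in C(X)$,
$$
\|\varphi(f)-\varphi'(f)\|\leq\max_{v\in V}\ \sup_{x,y\in\St(v)}|f(x)-f(y)|.
$$
If this happens for arbitrarily fine triangulations, then $\varphi$ is liftable.
\end{thm}
\begin{proof}
Divide the points of each $\theta_v$ as equally as possible into $m$ families. This gives summands $\theta_{v,1},\dots,\theta_{v,m}$ of infinite rank. Keep the eigenvectors of $\theta_{v,j}$ fixed, and move its points inside $\St(v)$ so that their normalized counting measures converge along $\omega$ to a measure with support $\St(v)$. Call the result $\theta'_{v,j}$. Let $\varphi'$ be obtained from $\varphi$ by making these replacements. It satisfies the displayed estimate. The homomorphisms
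$$
\theta^{(j)}:=\sum_{v\in V_j}\theta'_{v,j}\qquad(1\leq j\leq m)
$$
are mutually orthogonal, and $\theta^{(j)}$ is $r_j$-full on $Y_j$. The map $\varphi'$ is the orthogonal sum of $\alpha+\sum_j\theta^{(j)}$ and a liftable homomorphism. So it suffices to lift $\alpha+\sum_j\theta^{(j)}$.

We construct homomorphisms $\alpha^{(1)},\dots,\alpha^{(m+1)}$ such that $\rk\alpha^{(j)}\ll r_j$ and, for $j\leq i\leq m$, the following conditions hold: \ \\
(a) $\alpha^{(j)}$ is orthogonal to $\theta^{(i)}$, \ \\
(b) $\alpha^{(j)}$ induces a homomorphism $C(Y_i)\to\M/J_{r_{i+1}}$ whose reduced $KK$-class is zero.

We can take $\alpha^{(1)}:=\alpha$, since Proposition \ref{pro:decomposition}(i) with $j=0$ gives $\rk\alpha\ll r_1$. Given $\alpha^{(j)}$, Lemma \ref{lem:step} yields
$$
\alpha^{(j)}+\theta^{(j)}=\alpha^{(j+1)}+\lambda^{(j)},\qquad\rk\alpha^{(j+1)}\ll r_{j+1},
$$
where $\lambda^{(j)}$ is liftable and supported on $Y_j$. Condition (a) is clear. For $i>j$, both $\theta^{(j)}$ and $\lambda^{(j)}$ are liftable and supported on $Y_i$. Hence (b) passes to $\alpha^{(j+1)}$ by additivity and \eqref{eq:liftzero}.

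Finally, $\rk\alpha^{(m+1)}\ll1$ means that $\alpha^{(m+1)}=0$. Therefore $\alpha+\sum_j\theta^{(j)}=\sum_j\lambda^{(j)}$, which is an orthogonal sum of liftable homomorphisms. The last assertion follows from Lemma \ref{lem:diagonal}.
\end{proof}

\section{Characterization of nearly commuting matrices}\label{sec:main}

We begin with the case in which the reduced classes vanish automatically.

\begin{thm}\label{thm:real}
For a compact polyhedron $X$, the following are equivalent. \ \\
(i) Every unital homomorphism from $C(X,\R)$ to an ultraproduct of real matrix algebras is liftable. \ \\
(ii) $\dim X\leq4$ and $H_4(X;\Z)=0$.
\end{thm}
\begin{proof}
Assume (ii), and let $Y$ be a subcomplex in any triangulation. There are no $5$-simplices, so $H_4(Y;\Z)\subseteq H_4(X;\Z)=0$. In the Atiyah-Hirzebruch spectral sequence, the terms that contribute to $K_0^{\R}(Y)$ are $H_p(Y;KO_{-p}(\R))$ for $0\leq p\leq4$. The coefficient groups are $\Z,0,0,0,\Z$. Hence $K_0^{\R}(Y)$ is generated by points. All obstruction classes vanish by Corollary \ref{cor:detect}(ii), and Theorem \ref{thm:existence} gives (i).

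The converse is an index argument of a familiar kind (compare \cite{BLR}). If (ii) fails, then $X$ contains a connected subpolyhedron $Z$ with $H_4(Z;\mathbb{Q})\neq0$, namely a component or the boundary of a $5$-simplex. Choose $z\in K_0^{\C}(Z)$ whose Chern character is a non-zero element of $H_4(Z;\mathbb{Q})$. By \cite{DL}, every reduced $K$-homology class of $Z$ is represented by an asymptotic homomorphism from $C_0(Z\setminus\{\mathrm{pt}\},\C)$ to the compact operators. Compressing to finite-dimensional subspaces and unitizing, we obtain a unital homomorphism $\psi$ from $C(Z,\C)$ to an ultraproduct of complex matrix algebras. It satisfies
$$
\rk\psi(p)-s\rk\psi=\langle z,[p]\rangle
$$
for every projection $p$ of rank $s$ over $C(Z,\C)$.

Restrict $\psi$ to real functions and use $M_k(\C)\subset M_{2k}(\R)$. The resulting real homomorphism $\varphi$ has complexification $\psi\oplus\bar\psi$. The degree four Chern characters of $p$ and $\bar p$ agree, so $\rk\varphi(p)-s\rk\varphi=2\langle z,[p]\rangle$. This is non-zero for some $p$. It is zero for every liftable homomorphism supported on $Z$, so (i) fails.
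\end{proof}

\begin{cor}\label{cor:real}
The assertion of Theorem A holds for $d\leq4$ and fails for $d\geq5$. The analogous assertion holds for three unitary matrices with $U_i^{T}=U_i$, with commuting approximants of the same kind.
\end{cor}
\begin{proof}
Suppose that the assertion fails for some $d\leq4$ and $\e>0$. Counterexamples for $\delta=1/n$ define commuting self-adjoint contractions in a real ultraproduct $\M$, and hence a unital homomorphism $C([-1,1]^d,\R)\to\M$. It is liftable by Theorem \ref{thm:real}. Evaluating the lifts at the coordinate functions gives a contradiction.

For $d\geq5$, Theorem \ref{thm:real} provides a non-liftable homomorphism, and lifts of the coordinate functions give counterexamples. The real and imaginary parts of a symmetric unitary are commuting real symmetric matrices. So the last assertion follows by taking $X=\mathbb{T}^3$.
\end{proof}

In general, the obstruction classes can be computed from eigenvalues. By Weyl's inequality, two self-adjoint elements of a complex matrix ultraproduct are unitarily equivalent if and only if the ordered eigenvalue lists of their lifts become uniformly close along $\omega$. We return to the notation of Section \ref{sec:existence}, and write $\chi$ for the characteristic function of $(0,\infty)$.

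\begin{lem}\label{lem:weyl}
Let $1\leq j\leq m$, and let $h,h'\in M_k(C(X,\C))$ be Hermitian. Assume that $h(x)$ and $h'(x)$ have the same eigenvalues, with multiplicity, for all $x\in X$, and are invertible for $x\in Y_j$. If $\varphi(h)$ and $\varphi(h')$ are unitarily equivalent, then
$$
[\bar\alpha_j(\chi(h|_{Y_j}))]=[\bar\alpha_j(\chi(h'|_{Y_j}))]\quad\text{in }K_0(\M/J_{r_{j+1}}).
$$
\end{lem}
\begin{proof}
Put $r:=r_{j+1}$. Choose $\gamma>0$ such that $h$ has no eigenvalue in $[-3\gamma,3\gamma]$ on $Y_j$. Choose a continuous function $g\geq 0$ on $\R$ that equals $1$ on $[-2\gamma,2\gamma]$ and vanishes outside $[-3\gamma,3\gamma]$. Then $g(h)$ and $g(h')$ vanish on $Y_j$.

Lift $\theta$ to homomorphisms $\theta_n$. Lift $\alpha(h)$ and $\alpha(h')$ to Hermitian matrices on the orthogonal complement of $\theta_n(1_k)$. Let $N(t)$ and $N'(t)$ be the numbers of their eigenvalues greater than $t$. The matrices $\theta_n(h)$ and $\theta_n(h')$, acting on the range of $\theta_n(1_k)$, have the same eigenvalues. Let $N_\theta(t)$ be their common counting function.

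Since $\alpha(g(h))$ and $\alpha(g(h'))$ have entries in $J_r$, the functions $N$ and $N'$ vary on $[-\gamma,\gamma]$ only by amounts $\ll r$. Their values there represent the two classes in the statement. Lemma \ref{lem:outside}, applied to the entries of $g(h)$, gives $N_\theta(-\gamma)-N_\theta(\gamma)\leq br$ for some $b\in\N$.

Let $L\in\N$, and divide $[-\gamma,\gamma]$ into $L$ equal intervals. One of them, say $[t,t']$, satisfies $N_\theta(t)-N_\theta(t')\leq br/L$. Unitary equivalence and Weyl's inequality give
$$
N(t')+N_\theta(t')\leq N'(t)+N_\theta(t).
$$
Hence $N(0)-N'(0)\leq(b+1)r/L$. Since $L$ is arbitrary and the argument is symmetric, $|N(0)-N'(0)|\ll r$.
\end{proof}

\begin{thm}\label{thm:general}
A unital homomorphism $\varphi\colon C(X)\to\M$ is liftable if and only if it satisfies the following conditions: \ \\
(i) $\varphi(h)$ and $\varphi(h^{\downarrow})$ are unitarily equivalent for every $k$ and every Hermitian $h\in M_k(C(X,\C))$, \ \\
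(ii) $\kappa_Z(\varphi)=0$ in $KK(C(Z),\M)$ for every subpolyhedron $Z\supseteq\Sp(\varphi)$. \ \\
If $X$ is a polyhedron in $\R^4$, then (i) alone is sufficient.
\end{thm}
\begin{proof}
Point evaluations satisfy (i), so (i) is necessary. Condition (ii) is necessary by \eqref{eq:liftzero}.

Conversely, assume (i), and fix a triangulation. Given a projection $p\in M_k(C(Y_j,\C))$, extend $2p-1$ to a Hermitian function $h$ on $X$. Then $\chi(h^{\downarrow}|_{Y_j})$ is a locally constant diagonal projection with the same rank as $p$. Its image under $\bar\alpha_j$ is equivalent to $\bar\alpha_j^0(p)$. By Lemma \ref{lem:weyl}, the maps $\bar\alpha_j$ and $\bar\alpha_j^0$ therefore agree on $K^0(Y_j)$ for every $j$. For $j<m$ the number $r_{j+1}$ is infinite, so $\kappa_j=0$ by Corollary \ref{cor:detect}(iii).

It remains to treat $\kappa_m$. Since $P_m$ has finite rank, Lemma \ref{lem:outside} shows that $\Sp(\varphi)\setminus Y_m$ is finite. Thus $Z:=Y_m\cup\Sp(\varphi)$ is the disjoint union of $Y_m$ and a finite set. Under (ii), we have $\kappa_Z(\alpha)=\kappa_Z(\varphi)-\kappa_Z(\theta)=0$, and hence $\kappa_m=0$.

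Suppose instead that $X$ is a polyhedron in $\R^4$. The real case is covered by Theorem \ref{thm:real}. In the complex case, Alexander duality shows that $H_4(Y_m;\Z)=0$ and that $H_2(Y_m;\Z)\cong H^1(S^4\setminus Y_m;\Z)$ is torsion-free. So $K_0^{\C}(Y_m)\cong H_0(Y_m;\Z)\oplus H_2(Y_m;\Z)$ is torsion-free, and Corollary \ref{cor:detect}(iii) gives $\kappa_m=0$.

In either case, $\varphi$ is liftable by Theorem \ref{thm:existence}.
\end{proof}

For three matrices, one family of test functions is enough.

\begin{thm}\label{thm:triple}
For every $\e>0$ there is $\delta>0$ such that every triple $H$ of Hermitian contractions with $\|[H_i,H_j]\|<\delta$ and $\operatorname{asym}(H)<\delta$ is within $\e$ of a commuting Hermitian triple.
\end{thm}
\begin{proof}
Counterexamples for $\delta=1/n$ would define a non-liftable unital homomorphism $\varphi\colon C([-1,1]^3,\C)\to\M$. Put $\ell_x(y):=\sum_i(y_i-x_i)\sigma_i$, which has eigenvalues $\pm|y-x|$. The assumption on $\operatorname{asym}$ implies that $\varphi(\ell_x)$ and $\varphi(-\ell_x)$ are unitarily equivalent for all $x\in\R^3$.

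Fix a triangulation, and let $x\in\R^3\setminus Y_j$. Then $b_x:=\chi(\ell_x|_{Y_j})$ is the pullback of the Bott projection by $y\mapsto(y-x)/|y-x|$, and $\chi(-\ell_x|_{Y_j})=1_2-b_x$. Lemma \ref{lem:weyl} gives $2[\bar\alpha_j(b_x)]=2[\bar\alpha_j(1)]$. Since $K_0(\M/J_{r_{j+1}})$ is torsion-free, it follows that
$$
[\bar\alpha_j(b_x)]=[\bar\alpha_j(1)]=[\bar\alpha_j^0(b_x)].
$$
By Alexander duality, the first Chern classes of the $b_x$ generate $H^2(Y_j;\Z)$. So the $b_x$ and the characteristic functions of the components span $K^0(Y_j)\otimes\mathbb{Q}$. Therefore $\bar\alpha_j$ and $\bar\alpha_j^0$ agree on $K^0(Y_j)$. As in the previous proof, $K_0^{\C}(Y_j)$ is torsion-free. Corollary \ref{cor:detect}(iii) gives $\kappa_j=0$ for all $j$, so $\varphi$ is liftable by Theorem \ref{thm:existence}. This is a contradiction.
\end{proof}

\begin{rem}
Condition (i) of Theorem \ref{thm:general} does not follow from (ii). Take the normalized spin matrices of size $n$. Their localizer $L_0$ has $n+1$ eigenvalues near $1$ and $n-1$ eigenvalues near $-1$. Form the direct sum of $n$ copies of this triple and of a commuting triple of size $o(n)$ whose joint spectrum becomes dense in the unit ball. The limit homomorphism has the ball as its spectrum, so (ii) holds. However, the two middle eigenvalues of $L_0$ both tend to $1$, so (i) fails for $h=\ell_0$.
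\end{rem}

Our proof gives no explicit dependence of $\delta$ on $\e$. For two Hermitian matrices, Kachkovskiy and Safarov \cite{KS} showed that $\delta$ can be taken to be a constant multiple of $\e^2$.

\begin{que}
Can $\delta$ in Theorem A be taken to be a constant multiple of a power of $\e$?
\end{que}

\end{document}
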